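\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\alph*)},leftmargin=2.5em}

\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\GL}{\mathrm{GL}}
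\newcommand{\nor}{\mathrm{norm}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\begin{document}

\title[Linear Shafarevich conjecture for non-proper varieties]
{The linear Shafarevich conjecture for non-proper varieties
in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal complex algebraic variety, of any dimension and not
necessarily proper, and let $\varrho$ be a linear representation of $\pi_1(X)$
over a field of positive characteristic. We prove the following.
\begin{enumerate}
\item After a finite \'etale cover, $\varrho$ has a Shafarevich morphism whose
target has Stein universal covering. This morphism is proper exactly when
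$\varrho$ has infinite monodromy at infinity.
\item If $\varrho$ has finite kernel, the universal covering of $X$ is Zariski
open in a holomorphically convex space. It is itself holomorphically convex if
the monodromy at infinity is infinite. Together with the work of
Bakker--Brunebarbe--Tsimerman in characteristic zero, our results give the same
statement over every commutative ring.
\item If the monodromy at infinity is infinite, the covering defined by
$\ker\varrho$ is holomorphically convex for generic $\varrho$. For arbitrary
such $\varrho$, the only obstruction comes from subvarieties with virtually
abelian monodromy.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

\subsection{Steinness over the Shafarevich variety}
Shafarevich asked whether the universal covering of a smooth complex projective
variety is holomorphically convex. A counterexample has recently been announced
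\cite{OAI26}. The answer is positive when the fundamental group is linear over
$\bC$, by Eyssidieux \cite{Eys04} and Eyssidieux--Katzarkov--Pantev--Ramachandran
\cite{EKPR12}. After the construction of Shafarevich morphisms for quasi-projective
varieties in \cite{Bru23,DYK23}, Bakker, Brunebarbe and Tsimerman \cite{BBT24}
extended this theorem to non-proper varieties.

For coefficients of positive characteristic, Deng and Yamanoi constructed the
Shafarevich morphism of a normal quasi-projective variety
\cite[Theorem A]{DY24}. They proved holomorphic convexity when the representation
is faithful and the variety is projective of $\Gamma$-dimension at most two
\cite[Theorem B]{DY24}. The purpose of this paper is to treat all normal
varieties, proper or not, in every dimension. We use the following terminology,
adapted from \cite{BBT24}.

\begin{dfn}
Let $X$ be a normal variety. Let $C$ be a smooth curve, let $c\in C$, and let
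$C\setminus\{c\}\to X$ be a morphism which does not extend to $C$. The image of a
small circle around $c$ is called a \emph{loop at infinity}. A homomorphism
$\varrho$ from $\pi_1(X)$ to a group is \emph{nonextendable}, or has
\emph{infinite monodromy at infinity}, if it sends every loop at infinity to an
element of infinite order. It is \emph{large} if $\varrho(\pi_1(Z^\nor))$ is
infinite for every closed subvariety $Z\subset X$ of positive dimension.
\end{dfn}

If $X$ is proper, every homomorphism is nonextendable. Our first result
strengthens \cite[Theorem A]{DY24}.

\begin{thmx}[$\subset$ Theorem \ref{thm:stein}]\label{main:A}
Let $X$ be a normal variety and let $\varrho:\pi_1(X)\to\GL_N(K)$ be a
representation, where $K$ is a field of positive characteristic. There exist a
finite \'etale Galois cover $X'\to X$, a dominant morphism $s:X'\to S$ with
connected general fibers to a normal quasi-projective variety, and a large
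nonextendable representation $\varrho_S$ of $\pi_1(S)$ with
$s^*\varrho_S=\varrho|_{\pi_1(X')}$, such that
\begin{enumerate}
\item the universal covering of $S$ is Stein;
\item $s$ is proper if and only if $\varrho$ is nonextendable.
\end{enumerate}
In particular, if $\varrho$ is large and nonextendable, then the universal
covering of $X$ is Stein.
\end{thmx}

Since $\varrho_S$ is large, $s$ contracts exactly the subvarieties with finite
monodromy. It is therefore a Shafarevich morphism for $\varrho|_{\pi_1(X')}$.

\subsection{The Shafarevich conjecture over an arbitrary ring}
The next theorem removes from \cite[Theorem B]{DY24} the assumptions on
projectivity, on the dimension and on the coefficients.

\begin{thmx}[= Theorem \ref{thm:universal}]\label{main:B}
Let $X$ be a normal variety. Assume that there is a representation
$\pi_1(X)\to\GL_N(R)$ with finite kernel, where $R$ is any commutative ring. Then
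the universal covering $\wt X$ is a dense Zariski open subset of a normal
holomorphically convex space. If every loop at infinity has infinite order in
$\pi_1(X)$, then $\wt X$ is holomorphically convex.
\end{thmx}

The case $R=\bC$ is due to \cite{BBT24}. We use their results only for the
part of $R$ of characteristic zero. The condition at infinity cannot be omitted
from the last assertion (Example \ref{ex:puncture}).

\subsection{Intermediate coverings}
Let $\wt X_\varrho$ be the covering of $X$ defined by $\ker\varrho$. It need not
be holomorphically convex, even when $X$ is an abelian surface
(Example \ref{ex:cousin}). We show that this does not happen for generic
representations. Let $\Rep(X,N)$ be the affine $\overline\bF_p$-scheme of
homomorphisms $\pi_1(X)\to\GL_N$.

\begin{thmx}[= Theorem \ref{thm:components}]\label{main:C}
Let $X$ be a normal variety and let $M$ be a union of irreducible components of
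$\Rep(X,N)$. Set $H_M=\bigcap_{\sigma\in M(\overline\bF_p)}\ker\sigma$. If
$\pi_1(X)\to\pi_1(X)/H_M$ is nonextendable, then $\wt X/H_M$ is holomorphically
convex.
\end{thmx}

For an individual representation we have the following criterion.

\begin{thmx}[$\subset$ Theorem \ref{thm:criterion}]\label{main:D}
Let $\varrho$ be a nonextendable representation of the fundamental group of a
normal variety $X$, over a field of positive characteristic. Then $\wt X_\varrho$
is holomorphically convex if and only if, for every closed subvariety
$Z\subset X$ with $\varrho(\pi_1(Z^\nor))$ virtually abelian, the inverse image of
$Z$ in $\wt X_\varrho$ is holomorphically convex.
\end{thmx}

\subsection{Structure of the paper}
The proof in \cite{BBT24} first treats local systems with quasi-unipotent
monodromy at infinity, and then uses variations of mixed Hodge structure. Neither
step is available here. In characteristic $p$ a quasi-unipotent matrix has finite
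order, so a nonextendable representation is not quasi-unipotent along \emph{any}
loop at infinity.

After the preliminaries of \S\ref{sec:prelim}, we exploit this fact in
\S\ref{sec:proper}. It forces the spectral forms of the pluriharmonic maps to
have residues at infinity, and so gives a \emph{proper} morphism from a finite
cover of $X$ to a semiabelian variety. This morphism controls the ends of $X$,
along which the pluriharmonic maps need not be proper.

In \S\ref{sec:obstruction} we show that Steinness can fail only along a subvariety
with virtually abelian monodromy. The idea of applying a Lefschetz theorem to a
minimal bad subvariety is due to Eyssidieux \cite{Eys04}, after Simpson
\cite{Sim93a}. The use of Ax's theorem \cite{Ax72} at this point is taken from
\cite{BBT24}. We prove the non-proper statements that we need.

In \S\ref{sec:arithmetic} we obtain a substitute in characteristic $p$ for
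Simpson's theorem on absolute subsets in rank one \cite{Sim93b}. Its absence is
the difficulty pointed out in \cite{DY24}. As in the work of Esnault and Kerz
\cite{EK20,EK21}, we use the Galois action on deformation spaces. We combine it
with Chai's rigidity argument \cite{Cha08} and with Faltings' theorem, which plays
a similar role in \cite{EK20,Ler20}. The main theorems are proved in
\S\ref{sec:convex}.

\subsection*{Convention and notation}
\begin{itemize}[leftmargin=2em]
\item A variety is an integral separated scheme of finite type over $\bC$. A
resolution is a proper birational morphism from a smooth quasi-projective variety.
\item For a morphism $Z\to X$ we write $\varrho(\pi_1(Z))$ for the image of
$\pi_1(Z)$ under the pulled back representation. For a dominant morphism of normal
varieties, the image of the fundamental group has finite index.
\item A morphism $s:X\to S$ is proper if and only if a morphism
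$C\setminus\{c\}\to X$ extends to $C$ whenever its composite with $s$ does.
Nonextendability is preserved by proper pullback, and can be checked after a
proper surjective pullback.
\item We write a semiabelian variety as $G=\Lie G/\Lambda$ with
$\Lambda=\pi_1(G)$. Its maximal compact subgroup is $\Lambda_\bR/\Lambda$. For a
semiabelian subvariety $B$, the subgroup $\pi_1(B)\subset\Lambda$ is saturated.
\item Finitely generated linear groups over commutative rings are residually
finite (Malcev). We abbreviate plurisubharmonic to psh.
\end{itemize}

\section{Technical preliminaries}\label{sec:prelim}

\subsection{A criterion for Steinness}
We use the following classical facts on reduced complex spaces.
\begin{enumerate}[label={\rm(S\arabic*)},leftmargin=3em]
\item A space with a continuous strictly psh exhaustion function is Stein
\cite{Nar62b}.
\item The source of a finite surjective holomorphic map is Stein if and only if
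its target is \cite{Nar62a}. An unramified covering of a Stein space is Stein
\cite{Ste56}.
\item A continuous function is psh if it is subharmonic on every holomorphic disk
\cite{FN80}. Hence it is psh if its pullback by a proper surjective holomorphic
map is psh.
\end{enumerate}
The next lemma plays the role of the criterion of Mok used in \cite{BBT24}.

\begin{lem}\label{lem:stein}
Let $W$ be a second countable reduced complex space with a continuous exhaustion
function $\Phi$. Assume that every point has a neighborhood $U$ with a holomorphic
map $f:U\to\bC^m$ such that $f$ has discrete fibers and $\Phi-|f|^2$ is psh. Then
$W$ is Stein.
\end{lem}

\begin{proof}
Fix $x\in W$. Adding a constant to $f$ changes $|f|^2$ by a pluriharmonic function.
We may thus assume that $f^{-1}(0)=\{x\}$ and that $U$ is embedded in a ball with
coordinates $z$. Take an open neighborhood $U'\Subset U$ of $x$. For small
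$\delta>0$, the function
\[
h_x=\max\{\delta(1+|z|^2)-|f|^2,\,0\}
\]
is at most $1$ on $U'$ and vanishes near $\partial U'$. Extend it by zero. On $U'$
we have
\[
\Phi+h_x=\max\{\Phi-|f|^2+\delta(1+|z|^2),\,\Phi\}.
\]
So $\Phi+h_x$ is psh on $W$ and strictly psh on a neighborhood of $x$. Choose
points $x_1,x_2,\dots$ for which these neighborhoods cover $W$. Then
$\sum_{k\ge1}2^{-k}(\Phi+h_{x_k})$ is a continuous strictly psh exhaustion
function, and (S1) applies.
\end{proof}

\subsection{Specialization to global fields}
Let $X$ be a normal variety and let $\varrho:\pi_1(X)\to\GL_N(K)$ be a
representation over a field of characteristic $p$. The matrix entries of
$\varrho$ generate an $\bF_p$-algebra $A$ of finite type. Let $A\to F$ be a
homomorphism to a finite extension of $\bF_p(t)$. The semisimplification over
$\overline F$ of the resulting representation will be called a
\emph{specialization} of $\varrho$. It is defined over a finite extension of $F$,
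and its kernel contains $\ker\varrho$.

\begin{lem}\label{lem:special}
\leavevmode
\begin{enumerate}
\item Let $\Gamma\subset\pi_1(X)$ be finitely generated. If $\tau(\Gamma)$ is
finite for every specialization $\tau$, then $\varrho(\Gamma)$ is finite.
\item If $\varrho$ is nonextendable, then so is the product of some finite family
of specializations.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A finitely generated linear torsion group is finite. So if $\varrho(\Gamma)$
is infinite, it contains an element $\varrho(\gamma)$ of infinite order. Unipotent
matrices have finite order in characteristic $p$. Hence some coefficient $b$ of
the characteristic polynomial of $\varrho(\gamma)$ is transcendental over $\bF_p$.
The nonzero algebra $A\otimes_{\bF_p[b]}\bF_p(b)$ has a residue field which is
finite over $\bF_p(b)$. For the corresponding specialization $\tau$, the element
$\tau(\gamma)$ has infinite order.

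(b) We may assume that $X$ is smooth and quasi-projective, and we fix a simple
normal crossing compactification. Each connected component of a boundary stratum
gives a \emph{local fundamental group} $\bZ^k\to\pi_1(X)$, generated by the
meridians of the boundary divisors containing it. There are finitely many of
these, and every loop at infinity is conjugate into one of them. The elements of
$\bZ^k$ with finite order under a specialization $\tau$ form a saturated subgroup.
The intersection of these subgroups over all $\tau$ is attained by finitely many
$\tau$. By (a) it consists of the elements with finite order under $\varrho$.
\end{proof}

\subsection{Pluriharmonic maps and spectral forms}
We recall \cite[Theorems A and C]{DM24}, which extend \cite{GS92,BDDM22}.

\begin{thm}\label{thm:DM}
Let $X$ be a smooth quasi-projective variety. Consider a Zariski dense
representation of $\pi_1(X)$ in a connected reductive group over a non-archimedean
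local field. There is an equivariant, locally Lipschitz, pluriharmonic map $u$
from $\wt X$ to the enlarged Bruhat--Tits building with the following properties.
\begin{enumerate}
\item Over a dense Zariski open subset of $X$, the map $u$ is locally a
pluriharmonic map to an apartment.
\item For a finite Weyl invariant family $(\lambda_j)$ of linear forms spanning
the dual of the apartment, the forms $\partial(\lambda_j\circ u)$ define a
multivalued logarithmic $1$-form. That is, their elementary symmetric functions
are logarithmic symmetric differentials on $X$, and the forms themselves become
logarithmic $1$-forms on a resolution of a finite cover of $X$.\qed
\end{enumerate}
\end{thm}

\begin{proposition}\label{prop:harmonic}
Let $X$ be smooth and quasi-projective, and let $\tau$ be a specialization of
$\varrho$. There exist
\begin{itemize}[leftmargin=2em]
\item a metric space $(\Delta_\tau,d)$ with compact closed balls, on which
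$\tau(\pi_1(X))$ acts isometrically and properly discontinuously, every element of
infinite order having positive translation length;
\item a continuous equivariant map $u_\tau:\wt X_\tau\to\Delta_\tau$;
\item a proper, surjective, generically finite morphism $Y_1\to X$ from a smooth
quasi-projective variety, and logarithmic $1$-forms $\eta_1,\dots,\eta_m$ on $Y_1$;
\item a Zariski closed subset $\cN_\tau$ of the tangent bundle of $X$,
\end{itemize}
with the following properties. Here $u_\tau$ also denotes the pullback to
$Y_1\times_X\wt X_\tau$.
\begin{enumerate}
\item There is $C>0$ such that
$d(u_\tau(c(0)),u_\tau(c(1)))\le C\int_c\sum_j|\eta_j|$ for every smooth path $c$
in $Y_1\times_X\wt X_\tau$.
\item For $o\in\Delta_\tau$ and local primitives $f_j$ of $\eta_j$, the function
$d^2(u_\tau,o)-\sum_j|f_j|^2$ is psh.
\item The map $u_\tau$ is constant on a holomorphic disk in $\wt X_\tau$ if and
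only if the image of the disk in $X$ is tangent to $\cN_\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be a global field over which $\tau$ is defined. Put
$\Gamma=\tau(\pi_1(X))$, and assume first that its Zariski closure $\mathbf H$ is
connected. It is reductive because $\tau$ is semisimple. Since $\Gamma$ is
finitely generated, its entries are integral outside a nonempty finite set
$\Sigma$ of places. Thus $\Gamma$ is discrete in
$\prod_{v\in\Sigma}\mathbf H(F_v)$. This group acts properly on the product
$\Delta_\tau$ of the enlarged buildings, and each of its elements attains its
minimal displacement \cite[Theorem 4.1]{Par00}. An element of $\Gamma$ of
translation length zero therefore fixes a point, and has finite order.

Let $u_\tau$ be the product of the maps of Theorem \ref{thm:DM}, and collect their
forms $\eta_j$ on a common $Y_1$. We check (a) and (b) over a Zariski open subset
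where $u_\tau$ maps locally to an apartment. There (a) holds because the
$\lambda_j$ span. By the CAT(0) inequality, $d^2(\cdot,o)-|\cdot|^2$ is convex on
the apartment, so $d^2(u_\tau,o)-|u_\tau|^2$ is psh. This gives (b), once the
$\eta_j$ are multiplied by a small positive constant. Both properties extend
across a proper analytic subset: (a) by perturbing the path, and (b) by the
removable singularity theorem for continuous psh functions.

By (a) and (b), $u_\tau$ is constant on a disk in $Y_1\times_X\wt X_\tau$ exactly
when all the $\eta_j$ vanish on it. Disks in $X$ lift locally to $Y_1$ after a
ramified cover. So (c) holds if $\cN_\tau$ is the common zero set of the symmetric
differentials of Theorem \ref{thm:DM}.

In general, apply this construction to $\Gamma^\circ=\Gamma\cap\mathbf H^\circ$
on the corresponding finite \'etale cover. We get a $\Gamma^\circ$-equivariant map
$u^\circ:\wt X_\tau\to\Delta^\circ$. Let $\Delta_\tau$ be the space of
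$\Gamma^\circ$-equivariant maps $\Gamma\to\Delta^\circ$, a finite product of
copies of $\Delta^\circ$, and set $u_\tau(x)(\gamma)=u^\circ(\gamma x)$. Take all
the Galois translates of the forms, and the intersection of the translates of the
set $\cN$. All the properties are preserved.
\end{proof}

The proposition also holds for a finite family $\tau=(\tau_1,\dots,\tau_k)$ of
specializations, with $u_\tau=(u_{\tau_i})_i$ and $\cN_\tau=\bigcap_i\cN_{\tau_i}$.
By (b), (S3) and the maximum principle, $u_\tau$ is constant on every compact
connected analytic subset. If $X$ is only a normal variety, we apply the
proposition on a fixed resolution $X_1\to X$. Its fibers are compact and
connected, so $u_\tau$ descends to a continuous map $\wt X_\tau\to\Delta_\tau$.

\section{Properness of the Shafarevich morphism}\label{sec:proper}

\subsection{A proper morphism to a semiabelian variety}

\begin{proposition}\label{prop:albanese}
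Let $X$ be a normal variety and let $\varrho$ be a nonextendable representation
over a field of characteristic $p$. There exist a finite family $\tau$ of
specializations, a finite ramified Galois cover $Y\to X$ with $Y$ normal, a proper
morphism $a:Y\to G$ to a semiabelian variety, and invariant $1$-forms
$\eta_1,\dots,\eta_m$ on $G$, with the following properties. We denote by $f_j$ a
local primitive of $a^*\eta_j$.
\begin{enumerate}
\item For $o\in\Delta_\tau$, the function $d^2(u_\tau,o)-\sum_j|f_j|^2$ is psh
locally on $Y\times_X\wt X_\tau$.
\item If the $f_j$ are locally constant on a locally closed analytic subset
$A\subset Y$, then $u_\sigma$ is locally constant over $A$ for every
specialization $\sigma$.
\item A closed subvariety $Z\subset Y$ is contracted to a point by $a$ if and only
if $\varrho(\pi_1(Z^\nor))$ is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:special} and noetherianity, we can choose $\tau$ nonextendable
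and such that $\cN_\tau\subset\cN_\sigma$ for every specialization $\sigma$. Take
$Y_1\to X_1$ and the forms $\eta_j$ from Proposition \ref{prop:harmonic}. We may
assume that $\bC(Y_1)/\bC(X)$ is Galois. Let $Y$ be the normalization of $X$ in
$\bC(Y_1)$.

The $\eta_j$ come from invariant forms on the quasi-Albanese variety of $Y_1$. Let
$G$ be its quotient by the largest semiabelian subvariety on which they all
vanish, and let $a_1:Y_1\to G$ be the induced morphism. If the $\eta_j$ vanish on
a subvariety $Z\subset Y_1$, they vanish on the group generated by
$a_1(Z)-a_1(Z)$, and so $a_1(Z)$ is a point. Now $u_\tau$ is constant on the
fibers of $Y_1\to Y$. By Proposition \ref{prop:harmonic}(b) the $\eta_j$ vanish on
these fibers. Hence $a_1$ descends to $a:Y\to G$, and (a) follows from (S3).

To prove that $a$ is proper, it suffices to treat $a_1$. Let
$h:C\setminus\{c\}\to Y_1$ be a morphism such that $a_1\circ h$ extends to $C$.
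Then the forms $h^*\eta_j$ are holomorphic at $c$. Apply Proposition
\ref{prop:harmonic}(a) to circles shrinking to $c$. It shows that the monodromy of
$\tau$ around $c$ has translation length zero, hence finite order. Since $\tau$ is
nonextendable on $Y_1$, the morphism $h$ extends.

For (b), let $A_1\subset Y_1$ be the inverse image of $A$. The map $u_\tau$ is
constant on every disk in $A_1$. The image of such a disk in $X_1$ is tangent to
$\cN_\tau\subset\cN_\sigma$, so $u_\sigma$ is constant on it too. Hence $u_\sigma$
is locally constant over $A_1$. It is then locally constant over $A$, because
$A_1\to A$ is proper and surjective with connected fibers.

For (c), suppose that $a(Z)$ is a point. By (b), each group
$\sigma(\pi_1(Z^\nor))$ fixes a point of $\Delta_\sigma$, and so is finite. By
Lemma \ref{lem:special}, $\varrho(\pi_1(Z^\nor))$ is finite. Conversely, suppose
that this group is finite. Then $Z$ is complete, since $\varrho$ is nonextendable,
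and a finite \'etale cover of $Z^\nor$ lifts to $Y\times_X\wt X_\tau$. The map
$u_\tau$ is constant on this compact lift. By (a) the $\eta_j$ vanish on $a(Z)$,
which is therefore a point.
\end{proof}

\subsection{A factorization result}
We now allow more general coefficients. Let $R$ be a commutative ring in which $p$
is nilpotent, and let $\varrho:\pi_1(X)\to\GL_N(R)$. We may assume that $R$ is
finitely generated. Then $R_{\rm red}$ embeds in a finite product of copies of a
field $K$ of characteristic $p$, and we obtain a representation
$\bar\varrho:\pi_1(X)\to\GL_{N'}(K)$. The kernel of
$\GL_N(R)\to\GL_N(R_{\rm red})$ is nilpotent of finite exponent, hence locally
finite. Consequently
\begin{equation}\label{eq:ring}
\varrho(\Gamma)\text{ is finite}\iff\bar\varrho(\Gamma)\text{ is finite},
\qquad\text{for finitely generated }\Gamma\subset\pi_1(X).
\end{equation}

\begin{proposition}\label{prop:factor}
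Let $X$ be a normal variety and let $\varrho:\pi_1(X)\to\GL_N(R)$ be as above.
There exist
\begin{itemize}[leftmargin=2em]
\item a finite \'etale Galois cover $X'\to X$ with $\ker\varrho\subset\pi_1(X')$;
\item a dominant morphism $s:X'\to S$ with connected general fibers to a normal
quasi-projective variety;
\item a large nonextendable representation $\varrho_S:\pi_1(S)\to\GL_N(R)$,
\end{itemize}
such that $s^*\varrho_S=\varrho|_{\pi_1(X')}$ and
$\varrho_S(\pi_1(S))=\varrho(\pi_1(X'))$. The morphism $s$ is proper if and only if
$\varrho$ is nonextendable.
\end{proposition}

For projective $X$ and a field $R$ this is proved in \cite{DY24}. Partial
compactifications like the one in Step 1 below appear in \cite{Bru23,BBT24}.

\begin{proof}
Put $\Gamma=\varrho(\pi_1(X))$ and let $X_1\to X$ be a resolution.

\step{Step 1. A partial compactification.}
The images in $\Gamma$ of the local fundamental groups of $X_1$ contain only
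finitely many torsion elements. Choose a normal subgroup $\Gamma'\subset\Gamma$ of
finite index which contains none of the nontrivial ones. On the corresponding
cover $X_2\to X_1$, every loop at infinity has monodromy which is trivial or of
infinite order.

Let $\overline X_2$ be a simple normal crossing projective compactification, with
boundary $\sum_{i\in I}D_i$. In each local fundamental group
$\bZ^J\subset\bZ^I$, let $\Xi$ be the saturated subgroup of elements with
monodromy of finite order. Choose finitely many integral linear forms on $\bZ^I$
such that each $\Xi$ is cut out in $\bZ^J$ by some of them. To each such form
$\lambda=\sum c_ix_i$ attach the divisor $D_\lambda=\sum c_iD_i=D^+-D^-$, with
$D^\pm$ effective. Take a simple normal crossing projective compactification
$\overline X_2'\to\overline X_2$ of $X_2$ on which all the ideals
$\cO(-D^+)+\cO(-D^-)$ become invertible. Near any point of $\overline X_2'$, the
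pullback of each $D_\lambda$ is then effective or anti-effective.

Let $x$ be a boundary point of $\overline X_2'$. The meridians of the boundary
divisors through $x$ map to elements $e_1,\dots,e_k$ of a local fundamental group
$\bZ^J$. The integers $\lambda(e_j)$ are the multiplicities of these divisors in
the pullback of $D_\lambda$, so they are all $\ge0$ or all $\le0$. Therefore
\begin{equation}\label{eq:face}
\sum m_je_j\in\Xi\ \text{ with all }m_j\ge0
\quad\Longrightarrow\quad e_j\in\Xi\ \text{ whenever }m_j>0.
\end{equation}
Let $X_2^+\subset\overline X_2'$ be the complement of the boundary divisors whose
meridian has monodromy of infinite order. The other meridians have trivial
monodromy, so $\varrho$ extends to $\pi_1(X_2^+)$. By \eqref{eq:face}, the
extension is nonextendable.

\step{Step 2. A proper fibration.}
Apply Proposition \ref{prop:albanese} to $\bar\varrho$ on $X_2^+$. Let $H$ be the
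Galois group of $Y\to X_2^+$. The morphism $y\mapsto\sum_{h\in H}[a(hy)]$ descends
to a proper morphism $X_2^+\to\Sym^{|H|}G$. Let $s_2:X_2^+\to S_2$ be its Stein
factorization. The variety $S_2$ is normal and quasi-projective. By Proposition
\ref{prop:albanese}(c), $s_2$ contracts every subvariety with finite monodromy.

Let $F$ be a fiber of $s_2$. The morphism $a$ is locally constant over $F$, hence
so is every $u_\sigma$, by Proposition \ref{prop:albanese}(b). Thus
$\sigma(\pi_1(F))$ fixes a point of $\Delta_\sigma$ and is finite. By Lemma
\ref{lem:special} and \eqref{eq:ring}, $\varrho(\pi_1(F))$ is finite.

\step{Step 3. Descent.}
The morphism $s_2$ is topologically locally trivial over the strata of a finite
stratification. So the finite groups $\varrho(\pi_1(F))$ lie in finitely many
conjugacy classes. Choose a subgroup $\Gamma''\subset\Gamma'$, normal and of finite
index in $\Gamma$, which meets all of them trivially. Let $X'\to X$, $X_3\to X_2$
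and $X_3^+\to X_2^+$ be the corresponding covers. Let $s^+:X_3^+\to S$ be the Stein
factorization of $X_3^+\to S_2$.

The principal $\Gamma''$-covering of $X_3^+$ defined by $\varrho$ is trivial on
each fiber of $s^+$. By properness it is trivial over a neighborhood of each point
of $S$. Since the fibers are connected, it descends to $S$. This defines
$\varrho_S$. It is nonextendable because $s^+$ is proper and surjective. It is
large because every subvariety of $S$ is the image of a subvariety of $X_3^+$, and
$s^+$ contracts those with finite monodromy.

The fibers of the resolution $X_3\to X'$ have trivial monodromy. Hence
$s^+|_{X_3}$ descends to a morphism $s:X'\to S$. It is dominant with irreducible
general fibers, and $s^*\varrho_S=\varrho|_{\pi_1(X')}$. If $\varrho$ is
nonextendable, then $X_3^+=X_3$ and $s$ is proper. If $s$ is proper, then
$s^*\varrho_S$ is nonextendable, and so is $\varrho$.
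\end{proof}

\section{The obstruction to Steinness}\label{sec:obstruction}

\subsection{A Lefschetz theorem}
In this subsection $W$ is a normal complex space of pure dimension $r+1$, and
$f:W\to V=\bC^r$ is a holomorphic map satisfying the following condition.
\begin{itemize}[leftmargin=2.5em]
\item[$(*)$] The fibers of $f$ have pure dimension one. In each fiber, the points
at which $W$ is singular or $f$ is not a submersion form a discrete set.
\end{itemize}
We call an open set $U\subset W$ \emph{good} if the nonempty fibers of $f|_U$ are
connected.

\begin{lem}\label{lem:local}
The map $f$ is open, and every point of $W$ has a good neighborhood.
\end{lem}

\begin{proof}
Let $z\in W$, and assume $f(z)=0$. Choose a holomorphic function $w$ near $z$, with
$w(z)=0$, which is nonconstant on each branch of $f^{-1}(0)$. For a small disk
$D$, a small ball $\bB\subset V$ and a suitable connected neighborhood $U$ of $z$,
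the map $(f,w):U\to\bB\times D$ is a finite branched covering, and $z$ is the only
point over the origin. In particular $f$ is open.

By $(*)$, the map $(f,w)$ is a local isomorphism at the points of
$f^{-1}(0)\setminus\{z\}$ close to $z$. Shrinking first $D$ and then $\bB$, we may
assume that the branch locus $\mathcal B$ is contained in $\bB\times D'$, for a
concentric disk $D'\Subset D$. By purity, $\mathcal B$ is a hypersurface, possibly
empty, and it is finite over $\bB$. Fix $w_0\in D\setminus\overline{D'}$. The part
of $U$ over $\bB\times\{w_0\}$ is a disjoint union of sections of $f|_U$.

Let $\bB^\circ\subset\bB$ be the complement of the discriminant of
$\mathcal B\to\bB$. Let $U^\circ$ be the part of $U$ over
$(\bB^\circ\times D)\setminus\mathcal B$. It is connected because $U$ is normal and
connected. The map $U^\circ\to\bB^\circ$ is a locally trivial fibration with a
section, so its fibers are connected. Taking closures, we see that
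$U_v=U\cap f^{-1}(v)$ is connected for $v\in\bB^\circ$.

For any $v\in\bB$, the compact set $K_v=U_v\cap\{|w|\le|w_0|\}$ is a deformation
retract of $U_v$, and each of its components meets one of the sections. Suppose
that $K_v$ is covered by two disjoint open sets, both of which meet it. By
properness and continuity of the sections, the same is true of $K_{v'}$ for all
$v'$ near $v$. This is impossible for $v'\in\bB^\circ$. Hence $U$ is good.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
Let $W=\wt Z$ be the universal covering of a normal variety $Z$. Assume that $f$
satisfies $(*)$ and is equivariant for an action of $\pi_1(Z)$ on $V$ by
translations. Assume also that, for every compact $Q\subset V$, the image of
$f^{-1}(Q)$ in $Z$ is relatively compact. Then $f$ is open and surjective, and all
its fibers are connected.
\end{proposition}

\begin{proof}
Fix a $\pi_1(Z)$-invariant distance inducing the topology of $\wt Z$, with open
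balls $\bB(z,\delta)$. Let $v_0\in V$, and let $Q$ be the closed unit ball around
$v_0$. The set $f^{-1}(Q)$ is covered by the translates of a compact set. By Lemma
\ref{lem:local}, there are therefore $\delta>0$ and $0<\varepsilon<1$ such that, for
every $z\in f^{-1}(Q)$,
\[
\bB(z,2\delta)\text{ lies in a good open set},\qquad
f(\bB(z,\delta))\supset\bB(f(z),2\varepsilon).
\]
Put $\bB=\bB(v_0,\varepsilon)$. For $z\in f^{-1}(\bB)$ and $v\in\bB$, the set
$f^{-1}(v)\cap\bB(z,\delta)$ is nonempty and lies in a single connected component
$\kappa(z,v)$ of $f^{-1}(v)$. Moreover $\kappa(z,v)=\kappa(z',v)$ if $z$ and $z'$
are at distance less than $\delta$.

Let $O$ be a connected component of $f^{-1}(\bB)$. Then $\kappa(z,v)$ is independent
of $z\in O$. It is contained in $O$: indeed, if $U\supset\bB(z,2\delta)$ is good,
then $U\cap f^{-1}(\bB)$ is connected, since it maps openly onto $\bB$ with
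connected fibers. As $z\in\kappa(z,f(z))$, it follows that $O$ contains exactly one
connected component of $f^{-1}(v)$ for each $v\in\bB$.

Thus the space of connected components of fibers of $f$, with the quotient
topology, is a covering space of $V$. It is connected and $V$ is simply connected,
so it maps bijectively to $V$.
\end{proof}

\subsection{Reduction to virtually abelian monodromy}

\begin{thm}\label{thm:obstruction}
Let $X$ be a normal variety and let $\varrho$ be a large nonextendable
representation over a field of characteristic $p$. Assume that $\wt X_\varrho$ is
not Stein. Then there exist a normal variety $Z$ with $\dim Z\ge2$, a finite
morphism $Z\to X$, a finite morphism $a:Z\to G$ to a semiabelian variety with
$a_*:\pi_1(Z)\to\Lambda=\pi_1(G)$ surjective, and a saturated subgroup
$\Lambda_1\subset\Lambda$, such that
\begin{enumerate}
\item the group $\Gamma_1=a_*^{-1}(\Lambda_1)$ has finite image under $\varrho$;
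\item the only semiabelian subvariety $B\subset G$ with $\Lambda_1\subset\pi_1(B)$
is $G$;
\item $Z\times_X\wt X_\varrho$ is not Stein.
\end{enumerate}
In particular, $\varrho(\pi_1(Z))$ is virtually abelian.
\end{thm}

\begin{proof}
Take $\tau$ and $a:Y\to G$ from Proposition \ref{prop:albanese}. Since $\varrho$ is
large, $a$ is finite.

\step{Step 1. An exhaustion function.}
Let $\ell:G\to\bR^t$ be the quotient by the maximal compact subgroup. It is proper.
Its components lift to real linear forms on $\Lie G$, which we write as
$\operatorname{Re}l_i$ with $l_i$ complex linear. Let $E\subset\Lie G$ be the common
kernel of the $\eta_j$ and the $l_i$. It is a complex subspace, and $\exp E$ is
relatively compact in $G$. On $Y\times_X\wt X_\tau$ consider
\[
\Phi=d^2(u_\tau,o)+2\,|\ell\circ a|^2 .
\]
A sublevel set of $\Phi$ lies over a compact subset of $Y$. It is then compact,
because $\tau(\pi_1(X))$ acts properly discontinuously on $\Delta_\tau$. So $\Phi$
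is an exhaustion function.

Let $f_Y$ be the local holomorphic map on $Y$ with components $f_j$ and
$l_i\circ a$. The function $2(\operatorname{Re}l_i)^2-|l_i|^2$ is pluriharmonic, so
$\Phi-|f_Y|^2$ is psh. Suppose that the maps $f_Y$ have discrete fibers. Then
$Y\times_X\wt X_\tau$ is Stein by Lemma \ref{lem:stein}. By (S2), so are
$\wt X_\tau$ and its covering $\wt X_\varrho$, contrary to the assumption. Hence
$Y$ contains a \emph{leaf}, by which we mean a nonconstant holomorphic disk whose
image in $G$ is everywhere tangent to $E$.

\step{Step 2. A minimal subvariety.}
Choose a leaf $L$ whose Zariski closure has the smallest possible dimension. Let
$Z$ be the normalization of this closure; after shrinking, $L$ lifts to $Z$. After
a translation, replace $G$ by the smallest semiabelian subvariety a coset of which
contains $a(Z)$, and intersect $E$ with its Lie algebra. The sum map $Z^k\to G$ is
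dominant for large $k$, so $a_*\pi_1(Z)$ has finite index in $\pi_1(G)$. Lifting $a$
through an isogeny, we may assume that $a_*$ is surjective. We still have
$E\subset\Lambda_\bR$.

Put $V=\Lie G/E$ and $r=\dim V$. Let $\tilde a:\wt Z\to\Lie G$ be a lift of $a$,
and let $f:\wt Z\to V$ be the induced map. By the choice of $L$,
\begin{equation}\label{eq:minimal}
\text{every nonconstant disk in a fiber of $f$ has Zariski dense image in $Z$.}
\end{equation}

We claim that $f$ is generically a submersion. This is a case of \cite{Ax72}, and
we recall the argument. Let $\omega_1,\dots,\omega_r$ be the closed algebraic
$1$-forms on $Z$ given by a basis of $V^*$. They are linearly independent over
$\bC$, since $a(Z)$ generates $G$. Let $\omega_1,\dots,\omega_k$ be a maximal
subfamily which is independent over $\bC(Z)$, and suppose that $k<r$. Write
$\omega_r=\sum_{j\le k}h_j\omega_j$. Then $\sum_jdh_j\wedge\omega_j=0$. By Cartan's
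lemma, each $dh_j$ is a $\bC(Z)$-linear combination of $\omega_1,\dots,\omega_k$.
So $h_j$ is constant on the Zariski dense disk $L$, hence constant. This
contradiction proves the claim.

The points at which $Z$ is singular or $f$ is not a submersion thus form a proper
Zariski closed subset. It does not contain $L$, so $\dim Z\ge r+1$. By
\eqref{eq:minimal}, its inverse image meets each fiber of $f$ in a discrete set. No
fiber has dimension $\ge2$ at a point, since cutting with an algebraic hypersurface
through that point would contradict \eqref{eq:minimal}. Hence $\dim Z=r+1$ and
$(*)$ holds.

Let $Q\subset V$ be compact. Since $E\subset\Lambda_\bR$, the inverse image of $Q$
in $\Lie G$ has relatively compact image in $G$. As $a$ is finite, Proposition
\ref{prop:lefschetz} applies. So $f$ is open and surjective with connected fibers.

\step{Step 3. The subgroup $\Gamma_1$.}
Let $\Lambda_1\subset\Lambda$ be the smallest saturated subgroup such that
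$E\subset\Lambda_{1,\bR}$. If $\Lambda_1\subset\pi_1(B)$, then $E\subset\Lie B$. So
$a(L)$, and hence $a(Z)$, lies in a coset of $B$. This proves (b).

Put $V_1=\Lambda_{1,\bR}/E\subset V$ and
$\Omega=f^{-1}(V_1)=\tilde a^{-1}(\Lambda_{1,\bR})$. The closed set $\Omega$ is
connected, since it maps openly onto $V_1$ with connected fibers. The map
$\wt Z/\Gamma_1\to\Lie G/\Lambda_1$ is a base change of $a$, so it is finite. Hence
$\Omega/\Gamma_1$ is compact. A group acting properly discontinuously and
cocompactly on a connected locally compact space is finitely generated. So
$\Gamma_1$ is finitely generated.

\step{Step 4. Finiteness of the monodromy.}
Let $\sigma$ be any specialization of $\varrho$. By Proposition
\ref{prop:albanese}(b), the pullback of $u_\sigma$ to $\wt Z$ is constant on the
fibers of $f$, which are connected. It therefore equals $g\circ f$ for a continuous
equivariant map $g:V\to\Delta_\sigma$. By Kronecker's theorem, the image of
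$\Lambda_1$ is dense in $V_1$. So $g(V_1)$ lies in the closure of the orbit
$\sigma(\Gamma_1)\,g(0)$. This orbit is closed and discrete, and $V_1$ is connected.
Hence $\sigma(\Gamma_1)$ fixes $g(0)$, and is finite. Now (a) follows from Lemma
\ref{lem:special}.

If $r=0$, then $\Gamma_1=\pi_1(Z)$, which is impossible since $\varrho$ is large.
Thus $\dim Z\ge2$. The group $\varrho(\pi_1(Z))$ is residually finite and has a
finite normal subgroup with abelian quotient, so it is virtually abelian.

Finally, by (a) the image of $\Omega$ in $Z\times_X\wt X_\varrho$ is compact. It
contains a germ of analytic curve through each of its points. A strictly psh
function cannot attain a maximum on such a set. This proves (c).
\end{proof}

\section{Characters occurring in families of representations}\label{sec:arithmetic}
In this section we prove the result that rules out the situation of Theorem
\ref{thm:obstruction} for generic representations. Let $G$ be a complex semiabelian
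variety. We set
\[
\Lambda=\pi_1(G),\qquad\Lambda_p=\Lambda\otimes\bZ_p,\qquad
k=\overline\bF_p,\qquad T=\Hom(\Lambda,\bG_m),
\]
where $T$ is regarded as a torus in characteristic $p$.

If $G$ is defined over a finitely generated field $F\subset\bC$, then
$\Gal_F=\Gal(\overline F/F)$ acts on the Tate module $\Lambda_p$. Spread $G$ out
over a normal finitely generated $\bZ[1/p]$-algebra with fraction field $F$, and
take a Frobenius element at a closed point with $n$ elements in its residue field.
By Weil's theorem,
\begin{equation}\label{eq:weil}
\begin{gathered}
\text{its eigenvalues have absolute value $n$ on the toric part}\\
\text{and $\sqrt n$ on the abelian part.}
\end{gathered}
\end{equation}

\subsection{A lemma on semiabelian varieties}

\begin{lem}\label{lem:faltings}
Let $U\subset H_1(G,\bQ)$ be a subspace such that $U\otimes\bQ_p$ is stable under
$\Gal_F$. Then $U=H_1(B,\bQ)$ for a semiabelian subvariety $B\subset G$.
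\end{lem}

\begin{proof}
We are free to replace $F$ by finite extensions. Write $0\to G_0\to G\to A\to0$,
where $G_0$ is a split torus and $A$ is an abelian variety. The subspace
$U\cap H_1(G_0,\bQ)$ is the homology of a subtorus. Dividing by this subtorus, we
may assume that $U$ maps isomorphically to its image $\overline U\subset H_1(A,\bQ)$.

By Faltings' theorem over finitely generated fields \cite[Chapter VI]{FW84}, the
Galois module $V_pA=H_1(A,\bQ_p)$ is semisimple, with commutant
$\End(A)\otimes\bQ_p$. So $\overline U\otimes\bQ_p$ is the image of an element of
$\End(A)\otimes\bQ_p$. The condition $\operatorname{Im}e\subset\overline U$ on
$e\in\End(A)\otimes\bQ$ is $\bQ$-linear, so its space of solutions commutes with
extension of scalars. It follows that $\overline U$ is a sum of images of
endomorphisms of $A$. It is thus the homology of an abelian subvariety. Replacing
$G$ by the inverse image of this subvariety, we may assume that
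$\overline U=H_1(A,\bQ)$.

Now $U\otimes\bQ_p$ splits the sequence of Galois modules
$0\to V_pG_0\to V_pG\to V_pA\to0$. The extension $G$ is given by finitely many
points of $A^\vee(F)$, and the class of this sequence is given by their Kummer
classes in $H^1(F,V_pA^\vee)$. The group $A^\vee(F)$ is finitely generated by the
Mordell--Weil--N\'eron theorem \cite[Chapter 6]{Lan83}. So points with zero Kummer
class are torsion, and $G$ is isogenous to $G_0\times A$. Then $U\otimes\bQ_p$ is
the graph of an equivariant map $V_pA\to V_pG_0$. This map is zero by
\eqref{eq:weil}, so $U$ is the homology of the factor $A$.
\end{proof}

\subsection{A lemma on formal tori}
Let $q$ be a power of $p$. The points of the formal completion $\wh T$ of
$T_{\bF_q}$ at $1$, with values in a finite local $\bF_q$-algebra $(A,\mathfrak m)$,
are the continuous homomorphisms $\Lambda_p\to1+\mathfrak m$. Thus
$\End(\Lambda_p)$ acts on $\wh T$. The following is a variant of Chai's rigidity
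theorem \cite{Cha08}, and the proof uses his method.

\begin{lem}\label{lem:chai}
Let $W\subset T_{\bF_q}$ be a geometrically integral closed subscheme which contains
$1$ as a smooth point. Assume that its completion $\wh W$ at $1$ is stable under an
element $\phi\in\GL(\Lambda_p)$, no eigenvalue of which is a root of unity. Then $W$
is a subtorus.
\end{lem}

\begin{proof}
Replacing $\phi$ by a power, write $\phi=\exp\Theta$ with
$\Theta\in p^2\End(\Lambda_p)$. Then $\det\Theta\neq0$, and
\[
\phi^{q^m}=1+q^m\Theta+q^{2m}\Theta_m,\qquad\Theta_m\in\End(\Lambda_p).
\]
Write $\wh\cO_{W,1}=\bF_q[[x]]$ with $x=(x_1,\dots,x_d)$, and let
$\chi_x:\Lambda_p\to\bF_q[[x]]^\times$ be the tautological point. Since the
coefficients lie in $\bF_q$, we have $(\chi_x)^{q^m}=\chi_{x^{q^m}}$. Therefore
\[
\chi_x\circ\phi^{q^m}\equiv\chi_x\cdot(\chi_{x^{q^m}}\circ\Theta)
\quad\bmod(x)^{q^{2m}}.
\]
Let $h$ be a regular function on $T$ vanishing on $W$, and put
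\[
H(x,y)=h\big(\chi_x\cdot(\chi_y\circ\Theta)\big)
=\sum c_{\alpha\beta}\,x^\alpha y^\beta\in\bF_q[[x,y]].
\]
The stability of $\wh W$ gives $H(x,x^{q^m})\in(x)^{q^{2m}}$ for all $m$.

Suppose that $H\ne0$. Let $b$ be the least $|\beta|$ with some $c_{\alpha\beta}\ne0$,
and let $e$ be the least $|\alpha|$ among the nonzero terms with $|\beta|=b$. If
$q^m>e$, the part of $H(x,x^{q^m})$ of degree $e+bq^m$ is
\[
\sum_{|\alpha|=e,\ |\beta|=b}c_{\alpha\beta}\,x^{\alpha+q^m\beta}.
\]
It is nonzero, because these monomials are distinct. Since $e+bq^m<q^{2m}$ for large
$m$, this is a contradiction. So $H=0$.

Let $T'\subset T$ be the closed subscheme of points $t$ with $tW\subset W$. The ring
$\cO(W)$ injects into $\bF_q[[x]]$. So the vanishing of $H$ for all $h$ means that
$\chi_y\circ\Theta$ is a point of $T'$. It defines a local homomorphism
$\wh\cO_{T',1}\to\bF_q[[y]]$. For some $c$ we have
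$\Theta\Lambda_p\supset q^c\Lambda_p$. The ideal generated by the image of the
maximal ideal then contains $(\chi_y(\lambda)-1)^{q^c}$ for all $\lambda\in\Lambda$,
and so contains a power of $(y)$. Hence $\dim T'\ge d=\dim W$. On the other hand,
$T'(k)$ is a subgroup of $T(k)$ contained in $W(k)$. As $W$ is irreducible,
$W=T'_{\rm red}$ is a subtorus.
\end{proof}

\subsection{Linearity of families of characters}
Let $g:Z\to X$ be a morphism of normal varieties, and let $a:Z\to G$ be a morphism.
Let $\cP$ be the affine $\bF_p$-scheme of finite type whose points in a ring $A$ are
the pairs of homomorphisms $\sigma:\pi_1(X)\to\GL_N(A)$ and
$\chi:\Lambda\to A^\times$ such that
\begin{equation}\label{eq:eigen}
\sigma(g_*\gamma)\,e_1=\chi(a_*\gamma)\,e_1\qquad\text{for all }\gamma\in\pi_1(Z).
\end{equation}
Here $e_1$ is the first basis vector of $A^N$.

\begin{thm}\label{thm:linear}
Let $\cP_1$ be an irreducible component of $\cP_k$, and let $W$ be the closure of its
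image in $T_k$, both with the reduced structure. Then $W$ is a translate of
$\Hom(\Lambda/\pi_1(B),\bG_m)$ for a semiabelian subvariety $B\subset G$.
\end{thm}

\begin{proof}
Translating $a$, assume that it sends the base point of $Z$ to $0$. Choose a finitely
generated field $F\subset\bC$ over which the varieties, the morphisms and the base
points are defined. By the comparison with \'etale fundamental groups, $\Gal_F$ acts
continuously on the profinite completions of $\pi_1(X)$, $\pi_1(Z)$ and $\Lambda$,
compatibly with $g_*$ and $a_*$. If $A$ is a finite ring, then $\sigma$ and $\chi$
extend uniquely to the profinite completions, and \eqref{eq:eigen} persists. Thus
$\Gal_F$ acts on $\cP(A)$ and $T(A)$, functorially in $A$, and the projection
$\cP(A)\to T(A)$ is equivariant.

Take a general point $y\in\cP_1(k)$, with image $\chi_0\in W$. Then $y$ lies on no
other component of $\cP_k$, the varieties $\cP_1$ and $W$ are smooth at $y$ and
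$\chi_0$, and $\cP_1\to W$ is flat at $y$. Choose $q$ such that $\cP_1$, $W$ and $y$
are defined over $\bF_q$. After a finite extension of $F$, the group $\Gal_F$ fixes
$y$. It then acts compatibly on the completed local rings $\wh\cO_{\cP,y}$ and
$\wh\cO_{T,\chi_0}$ over $\bF_q$, because they pro-represent the functors of liftings
to finite local $\bF_q$-algebras. So it preserves the kernel of
\[
\wh\cO_{T,\chi_0}\longrightarrow(\wh\cO_{\cP,y})_{\rm red}=\wh\cO_{\cP_1,y}.
\]
By flatness, this kernel is the ideal of $W$.

Put $W'=\chi_0^{-1}W$. Since $\chi_0$ is fixed, the completion $\wh{W'}\subset\wh T$ is
stable under $\Gal_F$, which acts through $\GL(\Lambda_p)$. By \eqref{eq:weil}, Lemma
\ref{lem:chai} applies to a Frobenius element. Hence $W'=\Hom(\Lambda/\Lambda_2,\bG_m)$
for a saturated subgroup $\Lambda_2\subset\Lambda$. The submodule
$\Lambda_2\otimes\bZ_p$ is the common kernel of the points of $\wh{W'}$, so it is
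stable under $\Gal_F$. By Lemma \ref{lem:faltings}, $\Lambda_2=\pi_1(B)$ for some $B$.
\end{proof}

\section{Holomorphic convexity}\label{sec:convex}

\subsection{Intermediate coverings}
Let $\varrho$ be a nonextendable representation of $\pi_1(X)$ over a field of
characteristic $p$. Take $s:X'\to S$ and $\varrho_S$ from Proposition
\ref{prop:factor}. Then $\wt X_\varrho=X'\times_S\wt S_{\varrho_S}$ is proper over
$\wt S_{\varrho_S}$.

Suppose that $\wt X_\varrho$ is not holomorphically convex. Then $\wt S_{\varrho_S}$
is not Stein, and Theorem \ref{thm:obstruction} gives $Z\to S$, $a:Z\to G$ and
$\Lambda_1\subset\Lambda$. Let $Z_1$ be the normalization of an irreducible component
of $Z\times_SX'$ which dominates $Z$. We obtain
\begin{equation}\label{eq:setup}
X\xleftarrow{\ g\ }Z_1\longrightarrow Z\xrightarrow{\ a\ }G,
\end{equation}
where $g$ is finite and $Z_1\to Z$ is proper and surjective.

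\begin{thm}\label{thm:components}
Let $X$ be a normal variety and let $M$ be a union of irreducible components of
$\Rep(X,N)$. If $\pi_1(X)\to\pi_1(X)/H_M$ is nonextendable, then $\wt X/H_M$ is
holomorphically convex.
\end{thm}

\begin{proof}
Let $M_i$ be the components of $M$. Embed their function fields in an algebraically
closed extension $K$ of $k=\overline\bF_p$. Let $\varrho_i:\pi_1(X)\to\GL_N(K)$ be the
generic point of $M_i$, and put $\varrho=\bigoplus_i\varrho_i$. Then
$\ker\varrho=H_M$, since $M(k)$ is dense in $M$. Suppose that $\wt X_\varrho$ is not
holomorphically convex, and consider \eqref{eq:setup}. We also write $a$ for the
morphism $Z_1\to G$.

By Theorem \ref{thm:obstruction}(a) and residual finiteness, we may replace $Z_1$ by a
finite \'etale cover so that
\begin{equation}\label{eq:kill}
\gamma\in\pi_1(Z_1),\ a_*\gamma\in\Lambda_1\quad\Longrightarrow\quad g_*\gamma\in H_M .
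\end{equation}
Then $g^*\varrho$ factors through $\Lambda'=a_*\pi_1(Z_1)$, which has finite index in
$\Lambda$. Since $\varrho_S$ is large, one of the finitely generated abelian groups
$\varrho_i(\pi_1(Z_1))$ is infinite. One of its elements has an eigenvalue which is not
a root of unity. So the group has a common eigenvector whose character
$\chi:\Lambda'\to K^\times$ has infinite order. Extend $\chi$ to $\Lambda$, and conjugate
$\varrho_i$ so that the eigenvector is $e_1$. Then $(\varrho_i,\chi)$ is a $K$-point of
the scheme $\cP$ attached to $g:Z_1\to X$ and $a:Z_1\to G$.

Let $\cP_1$ be a component of $\cP_k$ containing this point. Its image in $\Rep(X,N)$
lies in an irreducible component containing $\varrho_i$. The components are stable under
conjugation, and $\varrho_i$ is conjugate to the generic point of $M_i$. So this
component is $M_i$.

Let $W$ and $B$ be given by Theorem \ref{thm:linear}. For $(\sigma,\psi)\in\cP_1(k)$ we
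have $H_M\subset\ker\sigma$. By \eqref{eq:eigen} and \eqref{eq:kill}, $\psi$ is trivial
on $\Lambda_1\cap\Lambda'$. The same then holds for all points of $W$, so
$\Lambda_1\cap\Lambda'\subset\pi_1(B)$. As $\pi_1(B)$ is saturated,
$\Lambda_1\subset\pi_1(B)$. Theorem \ref{thm:obstruction}(b) gives $B=G$. Thus $W$ is a
single $k$-point, and $\chi$ has finite order. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $X$ be a normal variety and let $\varrho$ be a nonextendable representation over a
field of characteristic $p$. The following are equivalent:
\begin{enumerate}
\item $\wt X_\varrho$ is holomorphically convex;
\item for every closed subvariety $Z_0\subset X$ with $\varrho(\pi_1(Z_0^\nor))$
virtually abelian, the inverse image of $Z_0$ in $\wt X_\varrho$ is holomorphically
convex.
\end{enumerate}
They hold if $\dim S\le2$ and $\varrho(\pi_1(X))$ is not virtually abelian.
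\end{thm}

\begin{proof}
A closed analytic subset of a holomorphically convex space is holomorphically convex,
so (a) implies (b).

Suppose that (a) fails, and consider \eqref{eq:setup}. The group $\varrho_S(\pi_1(Z))$
is virtually abelian. Hence so is $\varrho(\pi_1(Z_0^\nor))$, where $Z_0=g(Z_1)$. Assume
(b). Then $Z_1\times_S\wt S_{\varrho_S}$ is holomorphically convex, as it is finite over
the inverse image of $Z_0$. Let $Z_1\to Z'\to Z$ be the Stein factorization. Holomorphic
functions descend to $Z'\times_S\wt S_{\varrho_S}$, which is therefore holomorphically
convex too. Since $\varrho_S$ is large, it contains no compact analytic subset of
positive dimension, so it is Stein. By (S2), $Z\times_S\wt S_{\varrho_S}$ is Stein. This
contradicts Theorem \ref{thm:obstruction}(c).

Finally, if (a) fails and $\dim S\le2$, then $Z\to S$ is surjective because
$\dim Z\ge2$. So $\varrho(\pi_1(X))$ is virtually abelian.
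\end{proof}

\subsection{Universal coverings}

\begin{thm}\label{thm:stein}
Let $X$ be a normal variety and let $\varrho:\pi_1(X)\to\GL_N(R)$, where $p$ is nilpotent
in $R$. The variety $S$ of Proposition \ref{prop:factor} has Stein universal covering.
If $\varrho$ is large and nonextendable, then $\wt X$ is Stein.
\end{thm}

\begin{proof}
The first assertion is the second one applied to $(S,\varrho_S)$. So let $\varrho$ be
large and nonextendable. By \eqref{eq:ring}, so is
$\bar\varrho:\pi_1(X)\to\GL_{N'}(K)$. Take $M=\Rep(X,N')$. Then
$H_M\subset\ker\bar\varrho$, so $\pi_1(X)\to\pi_1(X)/H_M$ is large and nonextendable. By
Theorem \ref{thm:components}, $\wt X/H_M$ is holomorphically convex. By largeness it has
no compact analytic subset of positive dimension. Hence it is Stein, and so is $\wt X$
by (S2).
\end{proof}

In characteristic zero we use \cite[Theorem 1.3 and Corollary 1.5]{BBT24} in the
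following form. A complex local system on a normal variety becomes, after a finite
\'etale cover, the pullback of a local system under a morphism to a normal separated
algebraic space whose universal covering is Stein.

\begin{thm}\label{thm:universal}
Let $X$ be a normal variety, let $R$ be a commutative ring, and let
$\varrho:\pi_1(X)\to\GL_N(R)$ have finite kernel. Then $\wt X$ is a dense Zariski open
subset of a normal holomorphically convex space. If every loop at infinity has infinite
order in $\pi_1(X)$, then $\wt X$ is holomorphically convex.
\end{thm}

\begin{proof}
We may assume that $R$ is finitely generated. By primary decomposition and localization,
$R$ embeds in a finite product of artinian local rings $R_i$ with finitely generated
residue fields. Let $\varrho_i$ be the induced representations. If $R_i$ has residue
characteristic $p>0$, then $p$ is nilpotent in $R_i$, and Theorem \ref{thm:stein} applies
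to $\varrho_i$. Otherwise $R_i$ is a finite dimensional algebra over a coefficient field,
which embeds in $\bC$. Then $\varrho_i$ may be regarded as a complex representation, and
the result just quoted applies.

We obtain a finite \'etale cover $X'\to X$ and a morphism $s:X'\to S=\prod_iS_i$, such
that $\wt S$ is Stein and the kernel of $s_*:\pi_1(X')\to\pi_1(S)$ is contained in
$\ker\varrho$. This kernel is therefore finite.

Choose a compactification $\overline{X'}$ of $X'$. Let $X^+$ be the normalization of the
closure of the graph of $s$ in $\overline{X'}\times S$. It contains $X'$ as a dense open
subset and is proper over $S$. A connected component $W$ of $X^+\times_S\wt S$ is normal
and proper over $\wt S$, hence holomorphically convex. Since $\ker s_*$ is finite, $\wt X$
is a finite unramified covering of the dense Zariski open subset of $W$ lying over $X'$.
By the extension theorem of Grauert and Remmert \cite{GR58}, it extends to a finite
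covering of $W$ by a normal space. This space is holomorphically convex.

Assume now that every loop at infinity has infinite order. Then no loop at infinity of
$X'$ lies in $\ker s_*$. Hence $s$ is proper and $X^+=X'$. So $\wt X$ is finite over $W$,
and is holomorphically convex.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:puncture}
Let $X$ be the complement of a point in $(\bC^*)^2$. The group $\pi_1(X)=\bZ^2$ embeds in
$\GL_1(\bF_p(t))$ by $(m,n)\mapsto t^m(1+t)^n$. The universal covering is the complement
of a nonempty discrete subset of $\bC^2$. By Hartogs' theorem it is not holomorphically
convex. So a condition at infinity is needed in Theorem \ref{main:B}.
\end{example}

\begin{example}\label{ex:cousin}
This example goes back to Cousin. Let $X=\bC^2/\Lambda$ be a simple abelian surface, let
$\alpha:\Lambda\to\bZ$ be surjective, and put
$\varrho(\lambda)=t^{\alpha(\lambda)}\in\GL_1(\bF_p(t))$. Every curve generates $X$, so
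$\varrho$ is large. The covering $\wt X_\varrho=\bC^2/\ker\alpha$ contains a compact real
$3$-torus which is a union of images of complex lines. So it is not Stein, and by
largeness it is not holomorphically convex. Thus the obstruction of Theorem
\ref{main:D} does occur.
\end{example}

\begin{rem}
Let $\varrho$ be nonextendable, with semisimple Zariski closure. By Theorem
\ref{thm:criterion}, $\wt X_\varrho$ is holomorphically convex if $\dim S\le2$. We do not
decide here whether the obstruction of Theorem \ref{main:D} can occur for such $\varrho$
in higher dimension.
\end{rem}

\end{document}
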